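# Ricci flow and flatness under a Hardy inequality for the curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the inequality $K\int|\mathrm{Rm}|u^2\le\int|\nabla u|^2$, with $K\ge 10n$, yields an immortal complete Ricci flow along which it is preserved. No curvature bound, volume bound or Sobolev inequality is assumed. If $K\ge10n^{3/2}$, the Levi-Civita connections converge to that of a complete flat metric. In particular, a complete manifold with Sobolev constant $C_S$ and $C_S\|\mathrm{Rm}\|_{n/2}\le 1/(10n^{3/2})$ is diffeomorphic to $\mathbb R^n$. This answers questions of Huang–Peng and Lee–Lee.

## 1. Introduction

Manifolds are connected and have dimension $n\ge3$. Write $2^*=2n/(n-2)$, and consider the Sobolev inequality
$$\|u\|_{2^*}^2\le C_S\|\nabla u\|_2^2\qquad(u\in C_c^\infty(M)).\tag{S}$$

### Previous results

Extending E. Chen's theorem for asymptotically flat manifolds [C2], Chau and Martens [CM1] considered complete metrics of **bounded curvature** satisfying (S) and $C_S\|\mathrm{Rm}\|_{n/2}\le\delta(n)$, for an explicit $\delta(n)\le1/(40n^2)$. They proved that the Ricci flow is immortal, with $|\mathrm{Rm}|\le(5e)^{n/2}/t$ and $t\sup|\mathrm{Rm}|\to0$. If also $\mathrm{Rm}\in L^p$ for some $p<n/2$, the flow converges to a Euclidean metric.

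The strongest later results I know are these.

* Huang and Peng [HP] proved that $M$ is diffeomorphic to $\mathbb R^n$ without the $L^p$ hypothesis. They asked whether bounded curvature can be removed.
* M.-C. Lee and T.-K. Lee [LL], following [CCL, CHL, M], replaced bounded curvature by the bound $\operatorname{Vol}B(x,r)\le v_0r^n$ for all $x,r$. Their smallness threshold depends on $n,C_S,v_0$. They asked whether the volume bound is needed.
* Chau and Martens [CM2] replaced bounded curvature by equivalence to a complete metric of bounded curvature, together with a Morrey condition. They note that existence of the flow under (S) and small $\|\mathrm{Rm}\|_{n/2}$ alone was unknown.

### New results

We remove all these auxiliary hypotheses. We also replace the two remaining ones by the single weaker condition
$$K\int_M|\mathrm{Rm}|\,u^2\,dV\le\int_M|\nabla u|^2\,dV\qquad(u\in C_c^\infty(M)).\tag{$H_K$}$$
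By Hölder's inequality, (S) and $C_S\|\mathrm{Rm}\|_{n/2}\le1/K$ imply $(H_K)$.

**Theorem A.** *Let $(M^n,g_0)$ be complete and satisfy $(H_K)$ with $K\ge10n$. Then there is a smooth complete Ricci flow $g(t)$, $t\in[0,\infty)$, with $g(0)=g_0$, such that every $g(t)$ satisfies $(H_K)$ and*
$$|\mathrm{Rm}|\le\frac{3n}{Kt}.$$

**Theorem B.** *Suppose moreover that $K\ge10n^{3/2}$. As $t\to\infty$, the Levi-Civita connections of $g(t)$ converge smoothly to the Levi-Civita connection of a complete flat metric on $M$. Furthermore, the following are equivalent:*

1. *$M$ is simply connected;*
2. *$M$ is diffeomorphic to $\mathbb R^n$;*
3. *$g_0$ satisfies (S) with some constant;*
4. *every $g(t)$, $t\ge0$, satisfies (S) with a constant depending only on $n$.*

Thus a manifold carries a complete metric satisfying $(H_{10n^{3/2}})$ if and only if it carries a complete flat metric. In the setting of [CM1] we obtain the following.

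**Theorem C.** *Let $(M^n,g_0)$ be complete and satisfy (S), with*
$$\varepsilon:=C_S\|\mathrm{Rm}\|_{n/2}\le\frac1{10n^{3/2}}.$$
*Then $M$ is diffeomorphic to $\mathbb R^n$, and there is an immortal complete Ricci flow from $g_0$ with the following properties. Put $\mu(\lambda)=\operatorname{Vol}_{g_0}\{|\mathrm{Rm}_{g_0}|>\lambda\}$.*

* *(a) $|\mathrm{Rm}|\le3n\varepsilon/t$, and $t\sup_M|\mathrm{Rm}|\to0$ as $t\to\infty$.*
* *(b) If $\int_0^1\mu^{2/n}d\lambda<\infty$, then $g(t)$ converges smoothly to a metric $g_\infty$ isometric to Euclidean space. This condition holds if $\mathrm{Rm}_{g_0}\in L^p$ for some $0<p<n/2$.*
* *(c) If the Lorentz norm $I=\int_0^\infty\mu^{2/n}d\lambda$ is finite, then $e^{-C(n)I}g_0\le g_\infty\le e^{C(n)I}g_0$.*

**Examples.** Fix $K$ and take $\eta>0$ small. The metric $(1+|x|^2)^\eta dx^2$ on $\mathbb R^n$ satisfies $(H_K)$, by Hardy's inequality with a radially increasing weight. It is asymptotic to a nonflat cone, so $\|\mathrm{Rm}\|_{n/2}=\infty$. Its product with a flat torus satisfies $(H_K)$ but not (S).

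Quotients of hyperbolic space by rank-two Schottky groups of small critical exponent have bottom of spectrum $(n-1)^2/4$ [Su]. They satisfy $(H_K)$ with $K$ of order $n$ and carry no complete flat metric. So the threshold in Theorem B is optimal up to a factor $O(\sqrt n)$.

### Method

On compact domains, $(H_K)$ provides a one-form $\omega$ with
$$\operatorname{div}\omega\ge|\omega|^2+K|\mathrm{Rm}|.$$
This is the classical logarithmic substitution for positive Schrödinger operators, as in [FS]. The main new observation is that this *pointwise* inequality is preserved when $\omega$ evolves by the Hodge heat equation, and that it forces curvature decay. The existence proof therefore needs neither entropy nor covering arguments. We combine this observation with the restarting scheme of Hochard [Ho], Simon–Topping [ST2] and Lee–Topping [LTo].

## 2. Preliminaries

Write $\Box=\partial_t-\Delta$ and $\rho=|\mathrm{Rm}|=(R_{ijkl}R^{ijkl})^{1/2}$. Balls of $g(t)$ are denoted $B_t$. Unless stated otherwise, unspecified constants $C,c$ depend only on $n$. Cauchy–Schwarz gives
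$$|\mathrm{Ric}|\le\sqrt n\,\rho,\qquad|\mathrm{scal}|\le n\rho,\qquad|\mathrm{Ric}(e,e)|\le\tfrac12\sqrt n\,\rho\quad(|e|=1).\tag{2.1}$$
For the last bound, note that each $R_{1j1j}^2$ with $j>1$ occurs four times in $\rho^2$.

For continuous $u$, the statement "$\Box u\le F$ at a point" means that some $C^{2,1}$ function touches $u$ from below there and satisfies this inequality there. The standard inequality $\Box\rho^2\le-2|\nabla\mathrm{Rm}|^2+16\rho^3$ gives
$$\Box\rho\le8\rho^2.\tag{2.2}$$
At zeros of $\rho$, use the zero function as the barrier.

**Local existence** ([Ho]; see [LTo, Proposition 4.2]). There are $\alpha(n)\in(0,1]$ and $\Lambda(n)>1$ with the following property. If $(U,h)$ is possibly incomplete and $|\mathrm{Rm}_h|\le r^{-2}$, then there is a smooth Ricci flow on $U\times[0,\alpha r^2]$ with $\rho\le\Lambda r^{-2}$. Its initial metric equals $h$ on $\{x:B_h(x,r)\Subset U\}$.

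**Distance estimates** ([P, Lemma 8.3]; [ST1, Corollary 3.3 and §7]). Let $g(t)$ be a smooth Ricci flow on $U\times[0,T]$ with $\rho\le a/t$ and $B_0(p,r)\Subset U$. There is $\beta=\beta(n,a)$ such that
$$B_t(p,r-\beta\sqrt t)\subset B_0(p,r).\tag{2.3}$$
On this ball, $\Box(d_t(p,\cdot)+\beta\sqrt t)\ge0$ in the sense of upper barriers wherever $d_t(p,\cdot)>\sqrt t$. If the flow is complete, $d_t+\beta\sqrt t$ is nondecreasing in $t$.

Fix a smooth nonincreasing $\chi$ equal to $1$ on $(-\infty,\frac14]$ and to $0$ on $[\frac12,\infty)$. Set
$$\varphi=\chi\big((d_t(p,\cdot)+\beta\sqrt t)/r\big).$$
There is $\tau_0=\tau_0(n,a)\in(0,1)$ such that, for $t\le\tau_0r^2$,
$$\varphi(p,t)=1,\quad\operatorname{supp}\varphi(\cdot,t)\subset\overline{B_0(p,r/2)},\quad|\nabla\varphi|\le C/r,\quad\Box\varphi\le C/r^2.\tag{2.4}$$
Here $C$ is absolute, and the gradient bound also holds for the barriers.

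Part (a) of the next lemma is in the spirit of [C1]. Part (b) is a form of the local maximum principle of Lee–Tam [LTa].

**Lemma 1.** *Let $g(t)$ be a smooth Ricci flow on $U\times[0,T]$ with $\rho\le a/t$ and $B_0(p,r)\Subset U$. Let $u$ be continuous on $U\times[0,T]$.*

*(a) Let $\kappa>0$ and $\lambda\ge0$. Suppose $\Box u\le-\kappa u^2$ wherever $u>\lambda$. Then, for an absolute constant $C_0$,*
$$u(p,t)\le\lambda+\frac1{\kappa t}+\frac{C_0}{\kappa r^2}\qquad(0<t\le\min\{T,\tau_0r^2\}).$$
*If $u(\cdot,0)\le\lambda$, the term $1/(\kappa t)$ may be omitted.*

*(b) Suppose $u(\cdot,0)\le0$, $u\le a/t$, and $\Box u\le Wu$ wherever $u>0$. Assume $W$ is continuous on $U\times[0,T]$ and $W\le a/t$. Then $u(p,t)\le r^{-2}$ for $t\le\min\{T,\tau_1r^2\}$, where $\tau_1=\tau_1(n,a)>0$.*

*Proof.* Scale so that $r=1$, and assume $T\le\tau_0$. For $k\ge1$, (2.4) gives $\Box\varphi^{-k}\ge-Ck^2\varphi^{-k-2}$ on $\{\varphi>0\}$, in the sense of upper barriers.

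In each part we construct a function $b$ that exceeds $u$ near $t=0$ and near $\{\varphi=0\}$. If $u<b$ fails, there is a first contact point, and there the barriers satisfy $\Box u\ge\Box b$.

(a) Take $b=\lambda+1/(\kappa t)+C_0/(\kappa\varphi^2)$, omitting the middle term if $u(\cdot,0)\le\lambda$. For large $C_0$ we have $\Box b>-\kappa b^2$, so contact is impossible.

(b) Both $u$ and $W$ are bounded on $\overline{B_0(p,1)}\times[0,T]$. Hence $u,W\le2a/(t+\epsilon)$ there, for all small $\epsilon>0$. Put $m=2a+1$ and $b=A(t+\epsilon)^m\varphi^{-2m-2}$.

At a contact point $b\le2a/(t+\epsilon)$, so $(t+\epsilon)\varphi^{-2}\le(2a/A)^{1/(m+1)}$. For large $A=A(a)$, this gives
$$\frac{\Box b}b\ge\frac{m-Cm^2(t+\epsilon)\varphi^{-2}}{t+\epsilon}>\frac{2a}{t+\epsilon}\ge\frac{\Box u}u,$$
a contradiction. Letting $\epsilon\to0$ gives $u(p,t)\le At^m$, which is at most $1$ for small $t$. ∎

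## 3. The preserved inequality

A *coupled flow* is a Ricci flow together with a smooth one-form $\omega(t)$ solving
$$\partial_t\omega=\Delta\omega-\mathrm{Ric}(\omega),\tag{3.1}$$
where $\Delta$ is the connection Laplacian. Fix $K\ge10n$ and put
$$h=\operatorname{div}\omega,\qquad N=|\nabla\omega|,\qquad\ell=K\rho+|\omega|^2-h.$$
Then $|h|\le\sqrt nN$. Under parabolic rescaling we leave $\omega$ unchanged, so $h$, $N$, $|\omega|^2$ and $\ell$ scale like curvature.

**Lemma 2.** *Along a coupled flow,*
$$\Box|\omega|^2=-2N^2,\qquad\Box h=2\langle\mathrm{Ric},\nabla\omega\rangle.\tag{3.2}$$
*Moreover, $\Box\ell\le2\ell^2$ wherever $\ell>0$.*

*Proof.* In the first identity, the Ricci term in (3.1) cancels the variation of $g^{-1}$.

For the second, the contracted Bianchi identity gives $g^{ij}\partial_t\Gamma_{ij}^k=0$. Thus $\partial_th=2\langle\mathrm{Ric},\nabla\omega\rangle+\operatorname{div}\partial_t\omega$. The last term equals $\Delta h$, because divergence commutes with the Hodge Laplacian.

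By (2.1), (2.2) and (3.2),
$$\Box\ell\le8K\rho^2-2N^2+2\sqrt n\,\rho N\le(8K+n)\rho^2-N^2.$$
Since $K\rho\le\ell+\sqrt nN$, we have $K^2\rho^2\le6\ell^2+\frac65nN^2$. Also $(8K+n)/K^2\le0.81/n$. Therefore
$$\Box\ell\le\frac{4.86}n\ell^2+(0.972-1)N^2\le2\ell^2.\qquad∎$$

The next estimate turns an arbitrary bound $a/t$ into one independent of $a$.

**Proposition 3.** *For each $a\ge1$ there is $\tau=\tau(n,a)\in(0,1)$ with the following property. Suppose a coupled flow on $U\times[0,T]$ satisfies*
$$\ell(\cdot,0)\le0,\qquad\rho\le a/t,\qquad\ell\le a/t.\tag{3.3}$$
*If $B_0(p,2r)\Subset U$ and $0<t\le\min\{T,\tau r^2\}$, then at $(p,t)$,*
$$\ell\le r^{-2},\qquad K\rho+2|\omega|^2\le3n/t.$$

*Proof.* Scale so that $r=1$. Apply Lemma 1(b), with $W=2\ell$ and $2a$ in place of $a$, at each point of $B_0(p,1)$. It gives $\ell\le1$ on this ball for $t\le\tau_1(n,2a)$.

On this region put $Q=h+|\omega|^2+1$ and $y=\sqrt nN$. From $K\rho+|\omega|^2\le h+1\le y+1$ we obtain
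$$K\rho+2|\omega|^2\le Q\le2(y+1)$$
and
$$\Box Q\le-\frac{2y^2}n+2\rho y\le-\frac{2y^2}n+\frac{y(y+1)}{5n}.$$
Where $Q>100$ we have $y\ge0.49Q\ge49$, so
$$\Box Q\le-\frac{1.79}ny^2\le-\frac2{5n}Q^2.$$
Lemma 1(a), with radius $\frac12$, gives $Q(p,t)\le5n/(2t)+C$. This is at most $3n/t$ if $\tau$ is small enough. ∎

## 4. Proof of Theorem A

If $M$ is compact, taking $u=1$ in $(H_K)$ shows that $g_0$ is flat. So assume $M$ is noncompact, and fix $p\in M$. Given $a$, call a coupled flow on $B_0(p,R)\times[0,T]$ *admissible* if $g(0)=g_0$ and (3.3) holds.

### Step 1: starting the flow

*For every $a\ge1$ and $R>0$, there is an admissible flow on $B_0(p,R)$ for some positive time.*

Choose a smooth precompact domain $\Omega\Supset B_0(p,R+2)$. The first Dirichlet eigenvalue of $-\Delta-K\rho$ on $\Omega$ is nonnegative by $(H_K)$. It is in fact positive, by strict monotonicity under enlarging $\Omega$.

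Choose a smooth $V\ge K\rho$ so close to $K\rho$ that the first eigenvalue of $-\Delta-V$ is still positive. Let $w>0$ be its first eigenfunction. Then $\omega_0=-d\log w$ is smooth in $\Omega$, and
$$\operatorname{div}\omega_0-|\omega_0|^2=-\Delta w/w\ge K\rho.$$

Local existence on $B_0(p,R+2)$, at a small scale, gives a Ricci flow starting from $g_0$ on $B_0(p,R+1)$. On a smooth domain between $\overline{B_0(p,R)}$ and $B_0(p,R+1)$, solve the linear system (3.1) with zero boundary values. As initial data take $\zeta\omega_0$, where $\zeta$ has compact support in this domain and equals $1$ on $B_0(p,R)$. The functions $\rho$ and $\ell$ are bounded on $B_0(p,R)$, so (3.3) holds for a short time.

### Step 2: extending the flow

*There are $a,L\ge1$, depending only on $n$ and $K$, such that every admissible flow on $B_0(p,R)\times[0,T]$ with $R>4L\sqrt T$ yields one on*
$$B_0(p,R-4L\sqrt T)\times[0,(1+\alpha)T].$$

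Scale so that $T=1$, and put $U_j=B_0(p,R-jL)$. Let $r_0=\tau_0(n,\Lambda)^{-1/2}\ge1$. With $a$ to be fixed below, take
$$L=2\tau(n,a)^{-1/2}+\beta(n,a)+r_0.$$
Proposition 3, with $r=L/2$, shows that on $U_1$ at time $1$,
$$\rho\le1,\qquad|\omega|^2\le2n,\qquad\ell\le1.$$
Local existence gives a Ricci flow $\tilde g$ on $U_1\times[1,1+\alpha]$ with curvature at most $\Lambda$. By (2.3), $\tilde g(1)=g(1)$ on $U_2$.

Choose a smooth domain $\Omega$ with $U_3\Subset\Omega\Subset U_2$, and a cutoff $\zeta\in C_c^\infty(\Omega;[0,1])$ equal to $1$ on $U_3$. Let $\tilde\omega$ solve (3.1) for $\tilde g$ on $\Omega$, with zero boundary values and $\tilde\omega(1)=\zeta\omega(1)$. By (3.2) and the maximum principle, $|\tilde\omega|^2\le2n$.

Put $Z=|\tilde\omega|^2-\operatorname{div}\tilde\omega$. Then
$$\Box Z\le-|\nabla\tilde\omega|^2+n\Lambda^2,\qquad Z\le2n+\sqrt n\,|\nabla\tilde\omega|.$$
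Hence $\Box Z\le-Z^2/(8n)$ wherever $Z>4n\Lambda$. Also $Z(\cdot,1)\le\ell(\cdot,1)\le1$ on $U_3$.

For $x\in U_4$, (2.3) gives $B_1(x,r_0)\Subset U_3$. Apply the second form of Lemma 1(a) to $\tilde g$, with time origin $1$ and curvature constant $\Lambda$. We obtain
$$Z\le C_1(n)\quad\text{on }U_4\times[1,1+\alpha].$$
The constant $C_1$ does not depend on $a$, $L$ or $\zeta$. We may therefore fix $a=2(K\Lambda+C_1)$. Since $1+\alpha\le2$, the new flow satisfies $\rho,\ell\le a/t$ on $U_4$.

The two coupled flows agree on $U_4$ at time $1$. The equations determine their time derivatives from their spatial derivatives, so they join smoothly. This proves Step 2.

### Step 3: passing to the limit

Start with Step 1 and iterate Step 2 until the existence time first exceeds an integer $i$. The times increase geometrically, so the total loss of radius is at most $CL\sqrt i$, however small the first time was. Taking $R=i+CL\sqrt i$ gives an admissible flow $(g_i,\omega_i)$ on $B_0(p,i)\times[0,i]$.

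Fix a compact subset of $M\times[0,\infty)$. For large $i$, Proposition 3 with $r=i/4$ gives on this set
$$\rho_i\le\frac{3n}{Kt},\qquad\ell_i\le\frac{16}{i^2}.\tag{4.1}$$

The curvatures are also locally uniformly bounded near $t=0$, as in [C1, Corollary 3.2]. Indeed, suppose $\rho(\cdot,0)\le A$ on $B_0(x,2)$, and put $z(t)=A/(1-8At)$ for $t\le1/(16A)$. Then Lemma 1(b) applies to $\rho_i-z$, with $W=8(\rho_i+z)\le(8a+1)/t$.

Shi's local estimates for smooth initial data [Ch, Theorem 14.16] now bound all derivatives of curvature locally uniformly, down to $t=0$. Since $g_i(0)=g_0$, a subsequence converges locally smoothly to a Ricci flow $g(t)$ on $M\times[0,\infty)$. It satisfies $\rho\le3n/(Kt)$, and it is complete by (2.3).

Finally, for any smooth one-form $\omega$ and any $u\in C_c^\infty$,
$$\int(\operatorname{div}\omega-|\omega|^2)u^2=\int|\nabla u|^2-\int|du+u\omega|^2\le\int|\nabla u|^2.$$
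So (4.1) gives $K\int\rho_iu^2\le\int|\nabla u|^2+16i^{-2}\int u^2$ in the metric $g_i(t)$. Letting $i\to\infty$ proves $(H_K)$ for $g(t)$. ∎

## 5. Proof of Theorem B: the flat metric

Now assume $K\ge10n^{3/2}$, and put $\psi=3/20$. By Theorem A and (2.1), $|\mathrm{Ric}(e,e)|\le\psi/t$ for unit vectors $e$. Hence
$$(t/s)^{-\psi}|X|_s\le|X|_t\le(t/s)^\psi|X|_s\qquad(0<s\le t).\tag{5.1}$$
Shi's estimates on $[t/2,t]$ give $|\nabla^k\mathrm{Rm}|\le C_kt^{-1-k/2}$.

**The connections converge.** Let $\nabla^t$ be the connection of $g(t)$, and put $E_t=\nabla^t-\nabla^1$. The tensor $\dot E_t$ is linear in $\nabla\mathrm{Ric}$. So for $t\ge1$,
$$|(\nabla^t)^k\dot E_t|_1\le C_kt^{-3/2-k/2+(k+3)\psi}\le C_kt^{-21/20}.$$
The tensor $(\nabla^1)^k\dot E_t$ is a sum of contractions of $(\nabla^t)^j\dot E_t$, $j\le k$, with products of tensors $(\nabla^1)^iE_t$, $i<k$. By induction on $k$, it too is uniformly $O(t^{-21/20})$.

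Thus $\nabla^t$ converges with all derivatives, uniformly with respect to $g(1)$, to a torsion-free connection $D$. The curvature of $\nabla^t$ has $g(1)$-norm $O(t^{-1+4\psi})$, so $D$ is flat. For every $s>0$ we also have
$$|D-\nabla^s|_s\le C\int_s^\infty t^{-3/2}(t/s)^{3\psi}dt\le Cs^{-1/2}.\tag{5.2}$$

**The limit is complete.** Let $\gamma$ be a $D$-geodesic with initial velocity $X$. By (5.2), its speed $v=|\gamma'|_s$ satisfies $|v'|\le Cs^{-1/2}v^2$. By (5.1), $s^{-1/2}|X|_s\to0$ as $s\to\infty$. So for large $s$, we have $v\le2|X|_s$ on the part of $[0,1]$ where $\gamma$ is defined. Since $g(s)$ is complete, $\gamma$ extends to $[0,1]$. As $X$ is arbitrary, $D$ is geodesically complete.

**Volume growth is polynomial.** For $A\ge1$ put $t'=A^3t$. Lengths in $g(t)$ and $g(t')$ differ by a factor at most $A^{1/2}$. Hence
$$B_t(p,A\sqrt t)\subset B_{t'}(p,\sqrt{t'}),\qquad B_{t'}(p,A^{-2}\sqrt{t'})\subset B_t(p,\sqrt t).$$
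The volume forms differ by a factor at most $A^{n/2}$. Bishop–Gromov comparison at time $t'$ gives
$$\operatorname{Vol}_tB_t(p,A\sqrt t)\le CA^{3n}\operatorname{Vol}_tB_t(p,\sqrt t).\tag{5.3}$$
The same argument applies to the universal cover. By Milnor's orbit-counting argument, $\pi_1(M)$ has no nonabelian free subgroup, since such a subgroup would force exponential volume growth of the cover.

**The holonomy is bounded.** Let $H\subset GL(T_pM)$ be the holonomy group of $D$. Since $D$ is flat, $H$ is a quotient of $\pi_1(M)$.

Let $P\in H$ be parallel transport around a loop of $g(1)$-length $l$. By (5.1) and (5.2),
$$\|P\|_s\le\exp(Cs^{\psi-1/2}l)\qquad(s\ge1).$$
For $s=(1+l)^3$ the right side is at most $C$. Therefore
$$\|P\|_1\le Cs^{2\psi}=C(1+l)^{9/10}.$$
Applying this to iterates of the loop gives $\|P^k\|_1=o(|k|)$ as $k\to\pm\infty$. By the Jordan form, every $P\in H$ is diagonalizable over $\mathbb C$, with eigenvalues of modulus one.

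Tits' theorem [T, Theorem 1] says that a linear group in characteristic zero either contains a nonabelian free subgroup or is virtually solvable. A free subgroup of $H$ would lift to $\pi_1(M)$, so $H$ is virtually solvable. By the Lie–Kolchin theorem, applied to the identity component of its Zariski closure, $H$ has a finite-index subgroup $H_0$ that is triangularizable over $\mathbb C$.

Commutators in $H_0$ are both unipotent and diagonalizable, hence trivial. Thus $H_0$ is abelian and simultaneously diagonalizable, with eigenvalues of modulus one. It follows that $H_0$, and hence $H$, is bounded.

Consequently $H$ preserves an inner product on $T_pM$. Parallel transport extends it to a metric on $M$ whose Levi-Civita connection is $D$. This metric is flat and complete. This proves the first assertion of Theorem B, and also (1)⇔(2).

## 6. Proof of Theorem B: the Sobolev inequality

Since (4)⇒(3) is trivial, it remains to prove (1)⇒(4) and (3)⇒(1). We use Hölder's inequality in the form
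$$\|v\|_2\le\|v\|_{2^*}^\theta\|v\|_{3/2}^{1-\theta},\qquad\theta=\frac n{n+6}.\tag{6.1}$$
The next lemma moves test functions in either time direction.

**Lemma 4.** *Let $\hat g(\sigma)=g(t_0\pm\sigma)$ for $0\le\sigma\le T$, where all the times involved are positive. Let $0\le u\in C_c^\infty(M)$, and let $v$ be the bounded solution of $\partial_\sigma v=\Delta_{\hat g}v$ with $v(0)=u$. With norms taken in $\hat g(\sigma)$, the quantities $\|v\|_{3/2}$, $\|v\|_2$ and $\|\nabla v\|_2$ are nonincreasing. Moreover,*
$$\|v(T)\|_2^2\ge\|u\|_2^2-3T\|\nabla u\|_2^2.$$

*Proof.* The curvature and its derivatives are bounded on this time interval. So $v$ and its derivatives decay faster than any exponential in the distance. Also $|\nabla v|^2\le2v\sup|\nabla^2v|$, because $v\ge0$. These facts justify the integrations by parts below. By (2.1) and Bochner's formula,
$$\frac d{d\sigma}\int v^{3/2}\le-\frac43\int|\nabla v^{3/4}|^2+n\int\rho v^{3/2},$$
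$$\left|\frac d{d\sigma}\int v^2+2\int|\nabla v|^2\right|\le n\int\rho v^2,$$
$$\frac d{d\sigma}\int|\nabla v|^2\le-2\int|\nabla^2v|^2+(n+2\sqrt n)\int\rho|\nabla v|^2.$$
By completeness, $(H_K)$ extends to $W^{1,2}$. Apply it to $v^{3/4}$, $v$ and $|\nabla v|$ respectively, using $n/K\le1/10$ and Kato's inequality. ∎

**Proof of (1)⇒(4).** Here $(M,D)$ is affine $\mathbb R^n$. Given $x$ and $t>0$, choose affine coordinates centered at $x$ in which $g_{ij}(x,t)=\delta_{ij}$. By (5.2), $|Dg(t)|_t\le Ct^{-1/2}$. So the eigenvalues of $g_{ij}(t)$ lie in $[\frac12,2]$ on a coordinate ball of radius $c\sqrt t$.

Thus $\operatorname{Vol}_tB_t(x,\sqrt t)\ge ct^{n/2}$ for all $x$. Together with $\mathrm{Ric}\ge-g/t$, this gives, by Varopoulos' theorem (see [He, Chapter 3]),
$$\|v\|_{2^*}^2\le C\big(\|\nabla v\|_2^2+t^{-1}\|v\|_2^2\big)\qquad(v\in W^{1,2}(M,g(t))).\tag{6.2}$$

Fix $t_0>0$ and a nonzero $0\le u\in C_c^\infty$. Apply Lemma 4 forward, with $T=\|u\|_2^2/(6\|\nabla u\|_2^2)$. Then $\|v(T)\|_2^2\ge\frac12\|u\|_2^2$, while (6.2) gives $\|v(T)\|_{2^*}\le C\|\nabla u\|_2$. By (6.1),
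$$\|u\|_2\le C\|\nabla u\|_2^\theta\|u\|_{3/2}^{1-\theta}\quad\text{in }g(t_0).$$
By the truncation theorem of [BCLS], this Gagliardo–Nirenberg inequality implies (S), with a constant depending only on $n$. Letting $t_0\to0$ gives (S) for $g_0$ as well.

**Proof of (3)⇒(1).** We first show that there are $A=A(n)$ and $c_1=c_1(n,C_S)>0$ such that
$$\operatorname{Vol}_tB_t(p,A\sqrt t)\ge c_1t^{n/2}\qquad(t>0).\tag{6.3}$$

Fix $t$ and write $V_j=\operatorname{Vol}_tB_t(p,2^j\sqrt t)$. By (5.3), $V_{2m}/V_m\le C4^{3nm}$. So some $j$ with $m\le j<2m$ satisfies $V_{j+1}/V_j\le C4^{3n}$.

Choose a smooth $u\ge0$ equal to $1$ on $B_t(p,2^j\sqrt t)$, supported in the doubled ball, with $|\nabla u|\le2^{1-j}t^{-1/2}$. For $m=m(n)$ large and $A=4^m$, we have in $g(t)$
$$\operatorname{supp}u\subset B_t(p,A\sqrt t),\qquad6t\|\nabla u\|_2^2\le\|u\|_2^2.$$

Apply Lemma 4 backward, from time $t$ to a time $\epsilon>0$. Let $\varphi$ be the cutoff (2.4), with $r$ large. It is Lipschitz on $M\times[\epsilon,t]$ and nondecreasing in the backward time $\sigma$. Hence, for almost every $\sigma$,
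$$\begin{aligned}\frac d{d\sigma}\int\varphi^2v^2&\ge-2\int|\nabla v|^2-\frac Cr\int v|\nabla v|-n\int\rho v^2\\&\ge-3\|\nabla u\|_2^2-\frac Cr\|u\|_2\|\nabla u\|_2.\end{aligned}$$
We can therefore fix $r$, independently of $\epsilon$, so that at time $\epsilon$,
$$\|\varphi v\|_2\ge\tfrac12\|u\|_2,\qquad\|\nabla(\varphi v)\|_2\le\|\nabla u\|_2+\tfrac Cr\|u\|_2\le t^{-1/2}\|u\|_2.$$
Also,
$$\|\varphi v\|_{3/2}\le\|u\|_{3/2}\le\operatorname{Vol}_t(\operatorname{supp}u)^{1/6}\|u\|_2.$$

The function $\varphi v$ is supported in the fixed precompact ball $B_0(p,r)$. For small $\epsilon$, the metric $g(\epsilon)$ satisfies (S) on this ball with constant $2C_S$. Now (6.1) gives
$$\tfrac12\le(2C_S/t)^{\theta/2}\operatorname{Vol}_t(\operatorname{supp}u)^{1/(n+6)},$$
which proves (6.3).

Suppose now that $\pi_1(M)\ne1$. It acts freely by isometries on Euclidean space, so it is torsion-free. Choose a nontrivial element $\gamma$ and a lift $\tilde p$ of $p$. By (5.1), for $t\ge1$ and $k\ge0$,
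$$d_t(\tilde p,\gamma^k\tilde p)\le k\,t^\psi d_1(\tilde p,\gamma\tilde p).$$
So the number $m_t$ of deck transformations moving $\tilde p$ by at most $\sqrt t$ tends to infinity.

Lift $B_t(p,A\sqrt t)$ to the Dirichlet fundamental domain at $\tilde p$. Its $m_t$ translates are disjoint up to null sets and lie in $B_t(\tilde p,(A+1)\sqrt t)$. Bishop's inequality and (6.3) give $m_tc_1t^{n/2}\le Ct^{n/2}$, a contradiction for large $t$. This completes the proof of Theorem B. ∎

## 7. Proof of Theorem C

Condition $(H_K)$ holds with $K=1/\varepsilon$, or with every $K$ if $\varepsilon=0$. Theorems A and B give the flow, the bound $\rho\le3n\varepsilon/t$, the diffeomorphism, and a dimensional Sobolev constant at all times. For the remaining assertions we compare $\rho$ with a solution of a linear equation, adapting an argument from [CM2].

Let $\Omega_j$ be an exhaustion of $M$ by smooth precompact domains. For locally bounded measurable $f\ge0$, let $u=S_t^jf$ solve $\Box u=8\rho u$ on $\Omega_j$, with initial value $f$ and zero boundary values. These solutions increase with $j$. Put $S_tf=\lim_jS_t^jf$.

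For $\frac54\le q\le n$, condition $(H_K)$ gives
$$\frac d{dt}\int u^q\le-\frac{4(q-1)}q\int|\nabla u^{q/2}|^2+(8q+n)\int\rho u^q\le0,$$
because $\frac45K\ge9n$. On $[t/2,t]$ we have $\rho\le C/t$ and a dimensional Sobolev constant. The standard Moser iteration on this interval therefore gives
$$\|S_tf\|_\infty\le Ct^{-n/(2q)}\|f\|_{L^q(g_0)}\qquad(\tfrac54\le q\le n).\tag{7.1}$$

Write $\rho_0=\rho(\cdot,0)$. The function $z=\rho-S_t^j\rho_0$ is continuous on $\Omega_j\times[0,\infty)$ and vanishes at $t=0$. It satisfies $z\le C/t$ and $\Box z\le8\rho z$. Lemma 1(b) gives $z(x,t)\le r^{-2}$ whenever $B_0(x,r)\Subset\Omega_j$ and $t\le\tau_1r^2$. Letting $j\to\infty$ and then $r\to\infty$, we obtain
$$\rho(\cdot,t)\le S_t\rho_0.\tag{7.2}$$

**(a)** For $\lambda>0$, the function $f_\lambda=\rho_0\mathbf 1_{\{\rho_0>\lambda\}}$ lies in $L^{5/4}$. By (7.1) and (7.2),
$$t\sup_M\rho\le Ct^{1-2n/5}\|f_\lambda\|_{5/4}+C\|\rho_0-f_\lambda\|_{n/2}.$$
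Since $2n/5>1$, the claim follows by letting $t\to\infty$ and then $\lambda\to0$.

**(b)** If a set $F$ has finite $g_0$-volume $m$, then (7.1) with $q=n$ and $q=\frac54$ gives
$$\int_0^\infty\|S_t\mathbf 1_F\|_\infty\,dt\le C\int_0^\infty\min\big\{(mt^{-n/2})^{1/n},(mt^{-n/2})^{4/5}\big\}\,dt\le Cm^{2/n}.\tag{7.3}$$
We have $\rho_0\le f_1+\int_0^1\mathbf 1_{\{\rho_0>\lambda\}}\,d\lambda$. Since $S_t$ is given by a nonnegative kernel, it follows that
$$\int_1^\infty\sup_M\rho\,dt\le C\|f_1\|_{5/4}+C\int_0^1\mu^{2/n}d\lambda<\infty.$$
Hence $g(t)$ converges uniformly to a metric $g_\infty$ equivalent to $g(1)$.

The tensor $\nabla^1g(t)$ is a contraction of $E_t$ with $g(t)$, and $E_t$ converges smoothly by §5. By induction, $g(t)$ converges smoothly. The limit has Levi-Civita connection $D$, so it is complete and flat. Since $M$ is simply connected, it is Euclidean.

If $\rho_0\in L^p$ with $p<n/2$, then $\mu(\lambda)\le\|\rho_0\|_p^p\lambda^{-p}$, so the hypothesis of (b) holds.

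**(c)** Write $\rho_0=\int_0^\infty\mathbf 1_{\{\rho_0>\lambda\}}\,d\lambda$. By (7.2) and (7.3), $\int_0^\infty\sup_M\rho\,dt\le CI$. Integrating $\partial_tg=-2\mathrm{Ric}$ gives the stated bounds. ∎

## References

* [BCLS] D. Bakry, T. Coulhon, M. Ledoux, L. Saloff-Coste, *Sobolev inequalities in disguise*, Indiana Univ. Math. J. 44 (1995).
* [C1] B.-L. Chen, *Strong uniqueness of the Ricci flow*, J. Differential Geom. 82 (2009).
* [C2] E. Chen, *Convergence of the Ricci flow on asymptotically flat manifolds with integral curvature pinching*, arXiv:1907.13189.
* [CCL] P.-Y. Chan, E. Chen, M.-C. Lee, *Small curvature concentration and Ricci flow smoothing*, arXiv:2102.12840.
* [Ch] B. Chow et al., *The Ricci Flow: Techniques and Applications, Part II*, AMS, 2008.
* [CHL] P.-Y. Chan, S. Huang, M.-C. Lee, *Manifolds with small curvature concentration*, arXiv:2207.07495.
* [CM1] A. Chau, A. Martens, *Long-time Ricci flow existence and topological rigidity from manifolds with pinched scale-invariant integral curvature*, arXiv:2403.02564.
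* [CM2] A. Chau, A. Martens, *A note on Ricci flow from small curvature concentration and a Morrey-type condition*, arXiv:2603.28976.
* [FS] D. Fischer-Colbrie, R. Schoen, *The structure of complete stable minimal surfaces in 3-manifolds of non-negative scalar curvature*, Comm. Pure Appl. Math. 33 (1980).
* [He] E. Hebey, *Nonlinear Analysis on Manifolds: Sobolev Spaces and Inequalities*, Courant Lecture Notes 5.
* [Ho] R. Hochard, doctoral thesis, Université de Bordeaux, 2019.
* [HP] S. Huang, Z. Peng, *A note on a diffeomorphism criterion via long-time Ricci flow*, arXiv:2509.05802.
* [LL] M.-C. Lee, T.-K. Lee, *Local mollification of metrics with small curvature concentration*, arXiv:2510.12673.
* [LTa] M.-C. Lee, L.-F. Tam, *Some local maximum principles along Ricci flows*, Canad. J. Math. 74 (2022).
* [LTo] M.-C. Lee, P. M. Topping, *Three-manifolds with non-negatively pinched Ricci curvature*, arXiv:2204.00504.
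* [M] A. Martens, *Removing scalar curvature assumption for Ricci flow smoothing* (2025).
* [P] G. Perelman, *The entropy formula for the Ricci flow and its geometric applications*, arXiv:math/0211159.
* [ST1] M. Simon, P. M. Topping, *Local control on the geometry in 3D Ricci flow*, J. Differential Geom. 122 (2022).
* [ST2] M. Simon, P. M. Topping, *Local mollification of Riemannian metrics using Ricci flow, and Ricci limit spaces*, Geom. Topol. 25 (2021).
* [Su] D. Sullivan, *Related aspects of positivity in Riemannian geometry*, J. Differential Geom. 25 (1987).
* [T] J. Tits, *Free subgroups in linear groups*, J. Algebra 20 (1972).
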